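\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{eg}[thm]{Example}
\makeatletter
\let\c@equation\c@thm
\makeatother
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\MU}{\mathit{MU}}
\newcommand{\BP}{\mathit{BP}}
\DeclareMathOperator{\len}{length}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator*{\colim}{colim}

\title{Linear inequalities for the Morava $K$-theories of finite spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A finite $p$-local spectrum has a total Betti number $\beta_n$ in each Morava $K$-theory $K(n)$. Ravenel showed that these numbers are nondecreasing in $n$. We ask what other inequalities they satisfy.

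For $p\ge5$ we find all the linear ones. Every nonzero finite spectrum satisfies $\sum_n 2^{-n-1}\beta_n\ge1$, and this inequality, together with Ravenel's, describes the convex hull of the sequences that occur. We also classify the spectra for which equality holds, and prove a weaker inequality at the primes $2$ and $3$. The main step holds at every prime: torsion of high order in one connective Morava $K$-theory forces the Betti numbers to jump at greater heights.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Because it is additive on cofiber sequences, the Euler characteristic of a finite complex does not depend on the coefficient field. The sum of the Betti numbers does, and its variation measures torsion. In stable homotopy theory at a prime $p$, the Morava $K$-theories $K(n)$ supply infinitely many fields between $K(0)=H\mathbb Q$ and $H\F_p$. A finite spectrum $X$ therefore has a sequence of total Betti numbers
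\[ \beta_n(X)=\dim_{K(n)_*}K(n)_*X,\qquad n\ge0. \]
All of them have the parity of the Euler characteristic, and for large $n$ they equal $\dim H_*(X;\F_p)$. Ravenel~\cite[Theorem~2.11]{ravenel:loc}, building on Johnson and Wilson~\cite{jw}, proved that
\begin{equation}\label{eq:ravenel}
0\le\beta_0(X)\le\beta_1(X)\le\beta_2(X)\le\cdots.
\end{equation}
Mitchell~\cite{mitchell} showed that the first nonzero term can occur in any position. That position, the \emph{type} of $X$, determines the thick subcategory generated by $X$~\cite{hs}. These theorems describe the vanishing of the $\beta_n$ completely, but they leave open how their sizes are related.

We settle the linear form of this problem for $p\ge5$. We will prove that every nonzero finite $p$-local spectrum satisfies
\begin{equation}\label{eq:main}
\sum_{n\ge0}\frac{\beta_n(X)}{2^{n+1}}\;\ge\;1,
\end{equation}
and that the convex hull of the sequences $(\beta_n(X))$ consists exactly of the eventually constant sequences satisfying~\eqref{eq:ravenel} and~\eqref{eq:main}. Equality holds in~\eqref{eq:main} precisely for certain iterated cofibers, which include the generalized Moore spectra. At $p=2$ and $p=3$ we obtain only a weaker inequality, with $\sqrt p$ in place of $2$. We do not know whether~\eqref{eq:main} holds at those primes, and at no prime do we determine which individual sequences occur.

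The closest earlier result is~\eqref{eq:ravenel}. Kuhn and Lloyd~\cite{kl} have proved equivariant inequalities of a similar shape, which compare the Betti numbers of a finite complex with those of its fixed points. One can also view~\eqref{eq:main} as a chromatic relative of the total rank conjecture in commutative algebra. Walker~\cite{walker} proved that a nonzero module of finite length over a $d$-dimensional regular local ring in which $2$ is invertible has total Betti number at least $2^d$. For complexes with finite length homology this bound holds in characteristic two, by VandeBogert~\cite{vdb}, but fails in other characteristics, by Iyengar and Walker~\cite{iw}. Unlike these statements, \eqref{eq:main} has no acyclicity hypothesis, and it constrains the ranks at the intermediate heights as well as the total rank.

\subsection{Why connective theories?}

The examples of~\cite{iw} suggest that the module structure of $\MU\wedge X$ is not enough, and that cohomology operations are needed. We use them to compare the connective theories $k(i)$ and $k(j)$ for $i<j$.

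Picture formal group laws as points of a plane with coordinates $x=v_i$ and $y=v_j$. The two theories correspond to the two axes. A change of coordinate on the formal group carries the $x$-axis to the general line $y=wx$. Consequently, the $x$-torsion of $k(i)_*X$ can be read off from the filtration of the plane by total degree in $x$ and $y$. Meanwhile, $\beta_j(X)-\beta_i(X)$ can be read off from the filtration by powers of $x$. After smashing with $X$, these two filtrations differ by an amount controlled by the range of dimensions of the cells. Torsion whose order exceeds this amount must therefore be visible in both.

The last step is an interleaving argument, an idea we take from the stability theorem for persistence modules~\cite{ccggo,bl}. We apply it to the torsion created by attaching maps that cross large gaps between the dimensions of cells.

\subsection{Plan of the paper}

In \S\ref{sec:review} we fix models for the Morava $K$-theories and define their torsion invariants. The two filtrations are constructed in \S\ref{sec:staircase}, and the change of coordinate is carried out in \S\ref{sec:coordinates}. In \S\ref{sec:torsion} we compare the filtrations, which gives a quantitative form of~\eqref{eq:ravenel}. In \S\ref{sec:gaps} we apply this to cell structures, and in \S\ref{sec:main} we prove the main theorem and its corollaries. An elementary lemma on subdivisions of an interval is left to Appendix~\ref{sec:intervals}.

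\section{Review of Morava \texorpdfstring{$K$}{K}-theory}\label{sec:review}

All spectra are localized at $p$. A finite spectrum $X$ has a minimal cell structure, with one cell for each element of a basis of $H_*(X;\F_p)$, and we always use such a structure. We write $N(X)$ for the number of cells. If $X\ne0$, its \textbf{width} is the difference between the largest and smallest dimensions of its cells.

\begin{lem}\label{lem:window}
Suppose the cells of $X$ have dimensions in $[0,W]$. If a map of spectra $F\to F'$ is an isomorphism on $\pi_d$ for $m-W\le d\le m$, then $F_mX\to F'_mX$ is an isomorphism.
\end{lem}
\begin{proof}
The homotopy of $(\tau_{>m}F)\wedge X$ lies in degrees greater than $m$, and that of $(\tau_{<m-W}F)\wedge X$ lies in degrees less than $m$. Hence $F_mX$ is naturally isomorphic to $(\tau_{[m-W,m]}F)_mX$.
\end{proof}

We work in the $\infty$-category of modules over an $E_\infty$-ring $R$. Given an $R$-module $M$ and a countable family $(f_\alpha)$ of homogeneous elements of $R_*$, let $M/(f_\alpha)$ be the colimit, over finite subfamilies, of the tensor products of $M$ with the cofibers $R/f_\alpha$. If the family is a regular sequence for some well-ordering, then $\pi_*(R/(f_\alpha))=R_*/(f_\alpha)$. We will use two standard facts about these quotients; compare~\cite[Chapter~V]{ekmm} and~\cite{strickland}.

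\begin{lem}\label{lem:quotients}
Suppose $R_*$ is a domain concentrated in even degrees and each $f_\alpha$ is nonzero.
\begin{enumerate}
\item Every element of the ideal $(f_\alpha)$ acts null-homotopically on $R/(f_\alpha)$.
\item If each $f_\alpha$ acts null-homotopically on an $R$-module $M'$, then every module map $M\to M'$ extends over $M/(f_\alpha)$.
\end{enumerate}
\end{lem}
\begin{proof}
Multiplication by $f=f_\alpha$ on $R/f$ vanishes on the bottom cell, so it factors through an element of $\pi_{2|f|+1}(R/f)=0$. Since $R/f$ is a tensor factor of $R/(f_\alpha)$, this proves~(1). For~(2), any module map to $M'$ is annihilated by each $f_\alpha$. We can therefore extend over one cofiber at a time and pass to the sequential colimit.
\end{proof}

Let $v_n\in\BP_*$ be the Araki generators, with $v_0=p$, and put
\[ q_n=|v_n|=2(p^n-1). \]
Choose generators $\MU_*=\Z_{(p)}[u_1,u_2,\dots]$, with $|u_k|=2k$, so that Quillen's map $\MU_*\to\BP_*$ sends $u_{p^n-1}$ to $v_n$ and the other $u_k$ to zero. Put $u_0=p$, and write $v_n$ also for $u_{p^n-1}$. Then
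\[ k(n)=\MU/(u_k: k\ge0,\ k\ne p^n-1),\qquad K(n)=v_n^{-1}k(n). \]
Thus $k(n)_*=\F_p[v_n]$ for $n\ge1$, while $k(0)=H\Z_{(p)}$. In all cases $k(n)/v_n\simeq H\F_p$.

For finite $X$, the graded module $k(n)_*X$ is a direct sum of $\beta_n(X)$ free cyclic modules and finitely many shifts of modules $k(n)_*/v_n^r$.

\begin{defn}
For $e\ge1$, let $\ell_{n,e}(X)$ be the number of these torsion summands with $r\ge e$, and put
\[ \beta_{n,e}(X)=\beta_n(X)+2\ell_{n,e}(X). \]
\end{defn}

Let $h_{n,e}(X)$ be the total length of $(k(n)/v_n^e)_*X$, with $h_{n,0}=0$. A free summand contributes $e$ to this length, and a summand $k(n)_*/v_n^r$ contributes $2\min(e,r)$. Therefore
\begin{equation}\label{eq:difference}
\beta_{n,e}(X)=h_{n,e}(X)-h_{n,e-1}(X).
\end{equation}
In particular, as $e$ grows, $\beta_{n,e}(X)$ decreases from $\beta_{n,1}(X)=N(X)$ to $\beta_n(X)$.

\section{Staircase modules}\label{sec:staircase}

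Until the end of \S\ref{sec:torsion} we fix $0\le i<j$ and write
\[ x=v_i,\qquad y=v_j,\qquad A=k(i)_*,\qquad \delta=q_j-q_i. \]
The case $i=0$, in which $x=p$ and $A=\Z_{(p)}$, is included throughout. The theory attached to the plane is
\[ B=\MU/(u_k:k\ge0,\ k\ne p^i-1,\ k\ne p^j-1). \]
It satisfies $B_*=A[y]$ and $B/x\simeq k(j)$. By Lemma~\ref{lem:quotients}(1), $B_*X$ is a $B_*$-module. It is finitely generated when $X$ is finite.

We need functorial realizations of the monomial submodules of $B_*[x^{-1}]$, in the spirit of the monomial ideals of~\cite[\S2.4]{hhr}. Regard $\Z\times\Z_{\ge0}$ as a category with an arrow $(a,b)\to(a',b')$ when $a\ge a'$ and $b\ge b'$. The tensor product of the tower of multiplications by $x$ and the tower of multiplications by $y$ is a diagram of $\MU$-modules on this category, with values
\[ D(a,b)=\Sigma^{aq_i+bq_j}\MU. \]
We call $aq_i+bq_j$ the \textbf{degree} of $(a,b)$.

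\begin{defn}
A \textbf{staircase} is a subset $S\subseteq\Z\times\Z_{\ge0}$ closed under increasing either coordinate. We put
\[ \MU[S]=\colim_S D,\qquad B[S]=B\otimes_{\MU}\MU[S]. \]
These modules are functorial for inclusions of staircases.
\end{defn}

\begin{lem}\label{lem:staircase}
The module $\pi_*B[S]$ is the submodule of $B_*[x^{-1}]$ spanned over $\Z_{(p)}$ by the monomials $x^ay^b$ with $(a,b)\in S$. Moreover, $B[S+(1,0)]\simeq\Sigma^{q_i}B[S]$, and under this equivalence the inclusion $S+(1,0)\subseteq S$ induces multiplication by~$x$.
\end{lem}
\begin{proof}
If $S$ is generated by one point, that point is terminal and the first claim is clear. For staircases $S'$ and $S''$, every chain in $S'\cup S''$ lies in $S'$ or in $S''$. Hence $\MU[S'\cup S'']$ is the pushout of $\MU[S']$ and $\MU[S'']$ over $\MU[S'\cap S'']$.

Build a finitely generated staircase by adjoining its minimal points in order of increasing $b$. At each step the intersection is generated by one point, and its monomial submodule is the intersection of the two monomial submodules. The Mayer--Vietoris sequence is then short exact, which proves the first claim for such staircases. The general case follows by taking filtered colimits.

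For the second claim, the $x$-tower shifted by one step is its $q_i$-fold suspension. The shift map has the same components as multiplication by $x$. These two maps of towers are homotopic, since the obstructions lie in odd homotopy groups of $\MU$. Now tensor with the $y$-tower and with $B$, and take colimits.
\end{proof}

The two filtrations described in the introduction come from the increasing families
\[ S_n=\{(a,b):a+b\ge-n\},\qquad Q_c=\{(a,b):a\ge-c\}. \]
By Lemma~\ref{lem:staircase}, $\pi_*B[S_0]=A[y/x]$, and
\begin{equation}\label{eq:shifts}
B[S_n]_mX\cong B[S_0]_{m+nq_i}X,\qquad B[Q_c]_mX\cong B_{m+cq_i}X.
\end{equation}
In both families the transition maps are multiplication by $x$.

\section{Changing the coordinate}\label{sec:coordinates}

We will show that $B[S_0]$ sees the same torsion as $k(i)$. To do so we construct a module over $R=\MU\wedge\MU$ which splits into copies of $k(i)$ on the left and into copies of $B[S_0]$ on the right.

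We recall three facts about the right unit from~\cite[Chapter~4 and Appendix~A2]{ravenel:green}. First, $R_*=\MU_*[b_1,b_2,\dots]$. If $k+1$ is not a power of $p$, then $\eta_R(u_k)$ is a unit multiple of $b_k$ plus a polynomial in $b_1,\dots,b_{k-1}$ over $\MU_*$. The quotient of $R_*$ by $\eta_L(u_k)$ and $\eta_R(u_k)$, for all such $k$, is $\BP_*\BP=\BP_*[t_1,t_2,\dots]$. Second, $\eta_R(v_m)\equiv v_m$ modulo $(v_0,\dots,v_{m-1})$. Third, with $t_0=1$ and $F$ the universal $p$-typical formal group law,
\[ \sideset{}{^F}\sum_{k,l\ge0}t_k\,\eta_R(v_l)^{p^k}=\sideset{}{^F}\sum_{k,l\ge0}v_k\,t_l^{p^k}. \]
Every term of this identity lies in $I=(v_0,v_1,\dots)$, so modulo $I^2$ the formal sums are ordinary sums. This gives
\begin{equation}\label{eq:rightunit}
\eta_R(v_m)\equiv\sum_{k=0}^m v_k\,t_{m-k}^{p^k}\pmod{I^2}.
\end{equation}

Let $\Gamma=A\otimes_{\BP_*}\BP_*\BP=A[t_1,t_2,\dots]$. In this ring $\eta_R(v_m)=0$ for $m<i$, and $\eta_R(v_i)=x$. For $m>i$, \eqref{eq:rightunit} shows that
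\[ \eta_R(v_m)=x\,w_m\qquad\text{with}\qquad w_m\equiv t_{m-i}^{p^i}\pmod x. \]

\begin{lem}\label{lem:free}
The $w_m$ are algebraically independent over $A$. The ring $\Gamma$ is free over $A[w_{i+1},w_{i+2},\dots]$ on the set $\mathcal T$ of monomials in the $t_k$ with all exponents less than $p^i$.
\end{lem}
\begin{proof}
Map the free module on $\mathcal T$ over the abstract polynomial ring to $\Gamma$. This map is an isomorphism modulo $x$. Both sides are bounded below and finitely generated over $\Z_{(p)}$ in each degree, so the map is onto by Nakayama's lemma. Since $\Gamma$ has no $x$-torsion, the kernel vanishes modulo $x$, and hence vanishes.
\end{proof}

Put $w=w_j$, which has degree $\delta$, and let
\[ T=\Gamma/(w_m:m>i,\ m\ne j). \]
Then $T$ is free over $A[w]$ on $\mathcal T$. The left unit $\MU_*\to T$ factors through $A$. The right unit sends $v_i$ to $x$, sends $v_j$ to $xw$, and kills the other $u_k$. Thus it factors through an inclusion $B_*\subseteq A[w]$.

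The kernel of $R_*\to T$ is generated by a well-ordered regular sequence. Take first the $\eta_L(u_k)$ with $k\ne p^i-1$, then the $\eta_R(u_k)$ with $k+1$ not a power of $p$, and finally lifts of the $w_m$ with $m\ne j$. Let $E$ be the quotient of $R$ by this sequence. Then $E_*=T$, and the kernel acts null-homotopically on $E$ by Lemma~\ref{lem:quotients}(1). In particular $E_*X$ is a $T$-module, on which the left and right actions of $x$ agree.

\begin{prop}\label{prop:twosides}
For every finite spectrum $X$ there are isomorphisms
\begin{enumerate}
\item $E_*X\cong T\otimes_A k(i)_*X$ of graded $T$-modules;
\item $(E_*X)[x^{-1}]\cong T[x^{-1}]\otimes_{B_*}B_*X$ of graded $T$-modules;
\item $E_*X\cong\bigoplus_{\theta\in\mathcal T}\Sigma^{|\theta|}B[S_0]_*X$ of graded $A$-modules.
\end{enumerate}
\end{prop}
\begin{proof}
Regard $E$ as an $\MU$-module through the left unit. By Lemma~\ref{lem:quotients}(2), the map $\MU\to E$ representing $1$ extends to $k(i)\to E$. This induces a natural map $T\otimes_Ak(i)_*X\to E_*X$. Since $T$ is flat over $A$, it is a map of homology theories. It is an isomorphism on the sphere, which proves~(1).

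For the remaining parts we use the right unit. We obtain a map $B\to E$ in the same way. The ring $T[x^{-1}]$ is free over $A[w][x^{-1}]=B_*[x^{-1}]$, so the same argument proves~(2).

The minimal points of $S_0$ are the $(-n,n)$ for $n\ge0$. By the proof of Lemma~\ref{lem:staircase}, $\MU[S_0]$ is obtained by gluing the free modules $D(-n,n)$ along the spans
\[ D(-n,n)\xleftarrow{\ y\ }D(-n,n+1)\xrightarrow{\ x\ }D(-n-1,n+1). \]
Since $yw^n=xw^{n+1}$ in $T$, there is a map $\MU[S_0]\to E$ sending the generator of $D(-n,n)$ to $w^n$. By Lemma~\ref{lem:quotients}(2) it extends to $B[S_0]\to E$. On homotopy, this map identifies $A[y/x]$ with $A[w]\subseteq T$. Multiplying it by lifts to $R_*$ of the elements of $\mathcal T$ gives a map of $\MU$-modules
\[ \bigoplus_{\theta\in\mathcal T}\Sigma^{|\theta|}B[S_0]\longrightarrow E. \]
It is an isomorphism on homotopy, and~(3) follows.
\end{proof}

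For a graded $A$-module $V$, define the graded $\F_p$-vector space
\[ \sigma_e(V)=x^{e-1}V\cap\ker(x\colon V\to V). \]
This construction commutes with direct sums, and $\sigma_e(k(i)_*X)$ has total dimension $\ell_{i,e}(X)$.

\begin{cor}\label{cor:counts}
Let $X$ be a finite spectrum.
\begin{enumerate}
\item The rank of $B_*X$ over the domain $B_*$ is $\beta_i(X)$.
\item For large $d$, the function $d\mapsto\dim\sigma_e(B[S_0]_*X)_d$ has period $\delta$, and its sum over a period is $\ell_{i,e}(X)$.
\end{enumerate}
\end{cor}
\begin{proof}
Tensor parts~(1) and~(2) of Proposition~\ref{prop:twosides} over $B_*$ with the fraction field of $B_*$. We obtain isomorphic free modules over a nonzero commutative ring, of ranks $\beta_i(X)$ and $\rank B_*X$. This proves~(1).

Next apply $\sigma_e$ to parts~(1) and~(3) of the proposition, and take Poincar\'e series in $\Z((z))$. The series $\sum_{\theta}z^{|\theta|}$ is a nonzero factor of both sides. After canceling it, we find that the series of $\sigma_e(B[S_0]_*X)$ is that of $\sigma_e(k(i)_*X)$ divided by $1-z^\delta$. This proves~(2).
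\end{proof}

\section{Torsion and jumps of Betti numbers}\label{sec:torsion}

By a \textbf{sequence} we mean in this section a diagram $V_0\to V_1\to\cdots$ of $\Z_{(p)}$-modules. We call it \textbf{bounded} if its terms have uniformly bounded finite length. In that case we put
\[ \kappa_L(V)=\sum_{n=0}^{L-1}\len\ker(V_n\to V_{n+1}). \]

\begin{lem}\label{lem:subquotient}
If $V$ is a subquotient of a bounded sequence $U$, then $\kappa_L(V)\le\kappa_L(U)+O(1)$ as $L\to\infty$.
\end{lem}
\begin{proof}
Kernels can only become smaller on passing to a subobject, and cokernels on passing to a quotient. By additivity of length, $\kappa_L(V)$ differs from the corresponding sum of lengths of cokernels by $\len V_0-\len V_L$. For any bounded sequence this difference is $O(1)$.
\end{proof}

\begin{thm}\label{thm:jump}
Let $p$ be any prime and let $X$ be a nonzero finite spectrum of width $W$. If $0\le i<j$ and $e\,q_j>W$, then
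\[ \beta_j(X)\;\ge\;\beta_{i,e}(X)=\beta_i(X)+2\ell_{i,e}(X). \]
\end{thm}
\begin{proof}
After suspending, we may assume that the cells of $X$ lie in $[0,W]$. Let $M=B_*X$, and let $M[x]$ be the kernel of $x$ on $M$. This is a finitely generated module over $B_*/x=\F_p[y]$; call its rank $\nu$. Localizing at the prime $(x)$ of $B_*$ gives a discrete valuation ring, so $M/xM$ has rank $\nu+\rank M$ over $\F_p[y]$. The long exact sequence for $k(j)\simeq B/x$, together with Corollary~\ref{cor:counts}(1), now gives
\[ \beta_j(X)=\beta_i(X)+2\nu. \]
It remains to prove that $\ell_{i,e}(X)\le\nu$.

We first compare the two families of staircases. Fix $m\ge0$, and for $n\ge0$ put
\[ c(n)=\left\lfloor\frac{m+nq_j}{\delta}\right\rfloor. \]
Consider a point $(a,b)$ whose degree $d=(a+b)q_j-a\delta$ lies in $[m-W,m]$. If it belongs to $S_n$, then $-a\delta=d-(a+b)q_j\le m+nq_j$, so it belongs to $Q_{c(n)}$. If it belongs to $Q_{c(n)}$, then
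\[ (a+b)q_j=d+a\delta\ge-W-nq_j>-(n+e)q_j, \]
so it belongs to $S_{n+e-1}$.

Write $G(S)=B[S]_mX$. By these two observations and Lemmas~\ref{lem:window} and~\ref{lem:staircase}, the leftward maps in
\begin{multline*}
G(S_n)\longleftarrow G(S_n\cap Q_{c(n)})\longrightarrow G(Q_{c(n)})\\
\longrightarrow G(S_{n+e-1}\cup Q_{c(n)})\longleftarrow G(S_{n+e-1})
\end{multline*}
are isomorphisms. All the maps are induced by inclusions, and all five staircases increase with $n$. We therefore obtain maps of sequences
\begin{equation}\label{eq:interleave}
G(S_n)\longrightarrow G(Q_{c(n)})\longrightarrow G(S_{n+e-1})
\end{equation}
whose composite is the transition map.

Call an element of a sequence \emph{torsion} if it eventually maps to zero. Maps of sequences preserve torsion. Let $U_n$ be the torsion subgroup of $G(Q_{c(n)})$, and let $V_n\subseteq G(S_{n+e-1})$ be the image of the torsion subgroup of $G(S_n)$. By~\eqref{eq:interleave}, $V$ is a subquotient of $U$. By~\eqref{eq:shifts}, each $U_n$ is a homogeneous piece of the $x$-power torsion of $M$. That torsion is finitely generated over $B_*/x^r$ for some $r$, so $U$ is bounded.

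Now define
\[ f(d)=\dim\sigma_e(B[S_0]_*X)_d,\qquad g(d)=\dim M[x]_d. \]
By~\eqref{eq:shifts}, the kernel of $V_n\to V_{n+1}$ has length $f(m+(n+e-1)q_i)$. The map $U_n\to U_{n+1}$ is a composite of multiplications by $x$, so its kernel has length at most the sum of $g(m+cq_i)$ over $c(n)\le c<c(n+1)$. Since $g$ is bounded and $c(L)=Lq_j/\delta+O(1)$, Lemma~\ref{lem:subquotient} gives
\begin{equation}\label{eq:count}
\sum_{n=0}^{L-1}f\bigl(m+(n+e-1)q_i\bigr)\;\le\;\sum_{c=0}^{\lfloor Lq_j/\delta\rfloor}g(m+cq_i)+O(1).
\end{equation}

For large $d$, the function $f$ has period $\delta$ and sums to $\ell_{i,e}(X)$ over a period, by Corollary~\ref{cor:counts}(2). Similarly, $g$ eventually has period $q_j$ and sums to $\nu$ over a period. Add the inequalities~\eqref{eq:count} for $\delta q_j$ consecutive, sufficiently large values of $m$. The result is
\[ L\,q_j\,\ell_{i,e}(X)\;\le\;\frac{Lq_j}{\delta}\,\delta\,\nu+O(1). \]
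Letting $L\to\infty$ gives $\ell_{i,e}(X)\le\nu$.
\end{proof}

\begin{rmk}
For large $e$, Theorem~\ref{thm:jump} is Ravenel's inequality~\eqref{eq:ravenel}. For $e=1$ it says that $\beta_j(X)=N(X)$ once $q_j>W$, which is the familiar collapse of the Atiyah--Hirzebruch spectral sequence. We will need the values of $e$ in between.
\end{rmk}

\begin{eg}
Let $p$ be odd and let $X$ be the cofiber of $v_1\colon S^{2p-2}\to S/p$. Then $W=q_1+1$, while $\beta_0(X)=\beta_1(X)=1$ and $\ell_{0,1}(X)=1$. So the hypothesis of Theorem~\ref{thm:jump} cannot be weakened to $e\,q_j\ge W-1$.
\end{eg}

\section{Cutting a spectrum at its gaps}\label{sec:gaps}

Let $d_0<\dots<d_r$ be the dimensions in which $X$ has cells. The \textbf{gaps} of $X$ are the intervals between consecutive $d_l$, so their lengths add up to the width. Given a set of $k-1$ gaps, the skeleta lying below them filter $X$ with nonzero subquotients $Y_1,\dots,Y_k$. We call these the \textbf{pieces} obtained by cutting at those gaps. Their cell structures are minimal, and $\sum_lN(Y_l)=N(X)$.

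Long exact sequences give $\beta_i(X)\le\sum_l\beta_i(Y_l)$. If the gaps are long, the reverse inequality holds after a shift in height.

\begin{prop}\label{prop:cut}
Let $X$ have width $W$ and let $s\ge1$. If $Y_1,\dots,Y_k$ are obtained by cutting at gaps of length greater than $W/p^s$, then for all $i\ge0$ we have
\[ \beta_{i+s}(X)\;\ge\;\sum_{l=1}^k\beta_i(Y_l). \]
\end{prop}
\begin{proof}
Put $j=i+s$ and $e=\lfloor W/q_j\rfloor+1$. We claim that
\begin{equation}\label{eq:additive}
h_{i,\rho}(X)=\sum_lh_{i,\rho}(Y_l)\qquad\text{for }0\le\rho\le e.
\end{equation}
This is trivial for $\rho=0$, and for $\rho=1$ both sides count cells. Suppose $2\le\rho\le e$, and let $g$ be the length of one of the chosen gaps. Since $q_j=p^sq_i+2(p^s-1)\ge p^s(q_i+1)$, we have
\[ p^s\bigl((\rho-1)q_i+1\bigr)\le(\rho-1)q_j\le W<p^sg. \]
Thus $(\rho-1)q_i<g-1$.

The corresponding step of the filtration is a cofiber sequence $X'\to X''\to Y_l$. For some $d$, the cells of $X'$ have dimension at most $d$ and those of $Y_l$ have dimension at least $d+g$. The homotopy of $k(i)/v_i^\rho$ lies in degrees $[0,(\rho-1)q_i]$. In this theory, therefore, the homology of $X'$ lies in degrees less than $d+g-1$, and that of $Y_l$ lies in degrees at least $d+g$. So the connecting map vanishes, which proves~\eqref{eq:additive}.

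Since $e\,q_j>W$, Theorem~\ref{thm:jump}, \eqref{eq:difference} and~\eqref{eq:additive} give
\[ \beta_j(X)\ge\beta_{i,e}(X)=\sum_l\beta_{i,e}(Y_l)\ge\sum_l\beta_i(Y_l).\qedhere \]
\end{proof}

\section{The linear inequalities among Betti numbers}\label{sec:main}

We begin by describing the spectra for which equality will hold.

\begin{defn}
A \textbf{$0$-cube} is a suspension of the sphere spectrum. For $n\ge1$, an \textbf{$n$-cube} is the cofiber of a map between $(n-1)$-cubes which is an isomorphism on $K(n-1)$-homology and zero on mod~$p$ homology.
\end{defn}

By induction, an $n$-cube has $2^n$ cells and is $K(i)$-acyclic for $i<n$. Cubes exist for every $n$. Indeed, $S/p$ is a $1$-cube. For $n\ge1$, the periodicity theorem~\cite{hs} provides any $K(n-1)$-acyclic finite spectrum with a self-map of positive degree that is a $K(n)$-equivalence, and a high power of this map is zero on homology. The cubes built in this way are the generalized Moore spectra.

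\begin{thm}\label{thm:main}
Let $X$ be a nonzero finite $p$-local spectrum, and let $\lambda=\min(2,\sqrt p)$. Then
\[ \Psi(X):=(\lambda-1)\sum_{n\ge0}\frac{\beta_n(X)}{\lambda^{n+1}}\;\ge\;1. \]
For $p\ge5$ this is~\eqref{eq:main}, and equality holds if and only if $X$ is an $n$-cube for some $n$. In that case $\beta_i(X)=0$ for $i<n$ and $\beta_i(X)=2^n$ for $i\ge n$.
\end{thm}
\begin{proof}
We argue by induction on $N(X)$. Let $W$ be the width of $X$. If $W=0$, then $X$ is a wedge of spheres and $\Psi(X)=N(X)\ge1$.

Suppose $W>0$. Let $k_s$ be the number of pieces obtained by cutting at all gaps longer than $W/p^s$. By Lemma~\ref{lem:intervals}(1), there is an $s\ge1$ with $k_s\ge\lambda^s$. There are then at least two pieces $Y_l$, so each has fewer cells than $X$. Discarding the first $s$ terms of $\Psi(X)$ and applying Proposition~\ref{prop:cut}, we get
\begin{equation}\label{eq:induction}
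\Psi(X)\;\ge\;\lambda^{-s}\sum_l\Psi(Y_l)\;\ge\;\lambda^{-s}k_s\;\ge\;1.
\end{equation}

Now let $p\ge5$. If $X$ is an $n$-cube, then $\beta_i(X)=0$ for $i<n$ and $\beta_i(X)\le2^n$ for all $i$. Hence $\Psi(X)\le1$. By what we have just proved, equality holds and $\beta_i(X)=2^n$ for $i\ge n$.

Conversely, suppose $\Psi(X)=1$. We again use induction on $N(X)$. If $W=0$, then $X$ is a $0$-cube. Otherwise, the argument for~\eqref{eq:induction} shows that $k_s\le2^s$ for every $s$. By Lemma~\ref{lem:intervals}(2), $X$ has a gap longer than $W/p$. Cutting at this gap alone gives a cofiber sequence $Y\to X\to Y'$, and
\[ 1=\Psi(X)\ge\tfrac12\beta_0(X)+\tfrac12\Psi(Y)+\tfrac12\Psi(Y')\ge1. \]
Every inequality used here must be an equality. Thus $Y$ and $Y'$ are cubes, $\beta_0(X)=0$, and
\[ \beta_{i+1}(X)=\beta_i(Y)+\beta_i(Y')\qquad\text{for all }i\ge0. \]
Let $n$ be the smaller of the types of $Y$ and $Y'$. These equations give $\beta_n(X)=0$, so the attaching map $\Sigma^{-1}Y'\to Y$ is a $K(n)$-equivalence. Hence both pieces have type $n$, and both are $n$-cubes. The attaching map is zero on mod~$p$ homology by minimality, so $X$ is an $(n+1)$-cube.
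\end{proof}

It follows that for $p\ge5$ there are no further linear inequalities.

\begin{cor}\label{cor:hull}
Let $p\ge5$. The convex hull of the sequences $(\beta_n(X))_{n\ge0}$, where $X$ ranges over the nonzero finite $p$-local spectra, is the set of eventually constant real sequences $(\beta_n)$ such that
\[ 0\le\beta_0\le\beta_1\le\cdots\qquad\text{and}\qquad\sum_{n\ge0}2^{-n-1}\beta_n\ge1. \]
\end{cor}
\begin{proof}
This set is convex, and it contains the given sequences by~\eqref{eq:ravenel} and Theorem~\ref{thm:main}. Conversely, let $\beta$ belong to it, and let $\gamma^{(n)}$ be the sequence of an $n$-cube. With $\beta_{-1}=0$, we have a finite sum
\[ \beta=\sum_nc_n\gamma^{(n)},\qquad c_n=2^{-n}(\beta_n-\beta_{n-1})\ge0. \]
Moreover $c=\sum_nc_n=\sum_n2^{-n-1}\beta_n\ge1$. So $\beta$ is a convex combination of the sequences $c\gamma^{(n)}$. Each of these is a convex combination of $\lfloor c\rfloor\gamma^{(n)}$ and $\lceil c\rceil\gamma^{(n)}$, which are realized by nonempty wedges of $n$-cubes.
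\end{proof}

We do not know whether a spectrum of type $m$ must satisfy $\beta_m\ge2^m$. Theorem~\ref{thm:main} does show that any shortfall has a cost in cells, which grows exponentially with the number of heights at which the shortfall persists.

\begin{cor}
Let $p\ge5$ and let $X$ have type $m$. For every $n\ge m$,
\[ N(X)-2^m\;\ge\;(2^{n-m+1}-1)\bigl(2^m-\beta_n(X)\bigr). \]
In particular, $\dim K(m)_*X+\dim H_*(X;\F_p)\ge2^{m+1}$, with equality if and only if $X$ is an $m$-cube.
\end{cor}
\begin{proof}
We have $\beta_i(X)=0$ for $i<m$, $\beta_i(X)\le\beta_n(X)$ for $i\le n$, and $\beta_i(X)\le N(X)$ for all $i$. Hence
\[ 1\le\Psi(X)\le(2^{-m}-2^{-n-1})\beta_n(X)+2^{-n-1}N(X), \]
which rearranges to the first inequality. The second is the case $n=m$. Equality there forces $\Psi(X)=1$, so the last claim follows from Theorem~\ref{thm:main}.
\end{proof}

\appendix

\section{On subdivisions of an interval}\label{sec:intervals}

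The proof of Theorem~\ref{thm:main} used the fact that a subdivided interval has many long gaps at some scale.

\begin{lem}\label{lem:intervals}
Let $g_1,\dots,g_r$ be positive real numbers with sum $W>0$. For $s\ge1$ put $k_s=1+\#\{l:g_l>W/p^s\}$.
\begin{enumerate}
\item With $\lambda=\min(2,\sqrt p)$, there is an $s\ge1$ such that $k_s\ge\lambda^s$.
\item If $p\ge5$, then either $k_1\ge2$, or $k_s>2^s$ for some $s\ge2$.
\end{enumerate}
\end{lem}
\begin{proof}
We have $W=\int_0^W\#\{l:g_l>u\}\,du$. On the interval $[W/p^s,W/p^{s-1}]$ the integrand is at most $k_s-1$. Therefore
\begin{equation}\label{eq:layers}
1\le(p-1)\sum_{s\ge1}\frac{k_s-1}{p^s}.
\end{equation}

If $p\ge5$ and~(2) fails, the right side of~\eqref{eq:layers} is at most
\[ (p-1)\sum_{s\ge2}\frac{2^s-1}{p^s}=\frac2{p-2}+\frac1p\le\frac{13}{15}, \]
which is a contradiction. This proves~(2), and hence~(1) for $p\ge5$.

Now let $p$ be $2$ or $3$, so that $\lambda=\sqrt p$, and suppose $k_s<\lambda^s$ for all $s$. Then $k_1=1$. For even $s$ the number $\lambda^s$ is an integer, so $k_s\le\lambda^s-1$. The right side of~\eqref{eq:layers} is therefore at most
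\[ (p-1)\left(\sum_{s\ge1}\frac{\lambda^s-1}{p^s}-\frac{\lambda-1}p-\frac1{p^2-1}\right)=1+\frac{\lambda-1}p-\frac1{p+1}. \]
This is less than $1$, because $\sqrt2-1<\frac23$ and $\sqrt3-1<\frac34$. Again we have a contradiction.
\end{proof}

\end{document}
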